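\documentclass[a4paper,onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Rnet}{R_{\mathrm{net}}}
\newcommand{\barRnet}{\overline{R}_{\mathrm{net}}}
\newcommand{\Rres}{R_{\mathrm{res}}}
\newcommand{\barRres}{\overline{R}_{\mathrm{res}}}

\begin{document}

\title{The Optimal Net Rate of\\ Sign-Compute-Resolve Random Access}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In sign-compute-resolve random access, physical-layer network coding (PLNC) turns every slot of a Gaussian multiple-access channel into a noiseless adder channel. Signatures and tree splitting then recover the packets from their sums. Goseling, Stefanovi\'c and Popovski showed that the throughput tends to $1$ as the signatures grow, and that net rate $\frac12\log_2 P$ is achievable at signal-to-noise ratio $P$. They asked whether the remaining loss is inherent to PLNC. We determine the optimum. For $M$ users and $P\ge32$, the largest net rate of any strategy that runs on such an adder channel is exactly $\frac12\log_2(P+1/M)$, and it is attained with throughput $1$. The main contribution is the converse. We prove that the capacity for computing the sum of $L\ge2$ messages over the Gaussian multiple-access channel equals the compute-and-forward rate $\frac12\log_2(P+1/L)$ for all $P\ge32$, and for all $P\ge12$ if $L=2$. No structure is assumed of the codes. To our knowledge, the best previous upper bound was the cut-set bound $\frac12\log_2(P+1)$.
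\end{abstract}

\section{Introduction}\label{sec:intro}

A receiver in a random access system knows neither the noise nor the set of users that are transmitting. The sign-compute-resolve framework of Goseling, Stefanovi\'c and Popovski~\cite{GSP} deals with these two unknowns in separate layers. Physical-layer network coding (PLNC) removes the noise and delivers the sum of the packets sent in a slot. A contention resolution algorithm then collects enough sums to solve for the packets.

The algorithm in~\cite{GSP} uses signatures that identify up to $K$ out of $M$ users, and splits larger collisions at random. The expected number of slots $S(L)$ that it needs for $L>K$ active users satisfies~\cite[Theorem~4]{GSP}
\begin{equation}\label{eq:old}
\Big(1+\frac1K\Big)L-1\;\le\; S(L)\;\le\;\Big(1+\frac{2}{(K+1)(1-2^{-K})}\Big)L-1 .
\end{equation}
Hence the throughput tends to $1$ as $K$ grows. For long packets and the best $K$, the net rate is $\frac12\log_2P$ bits per channel use, where $P>1$ is the signal-to-noise ratio~\cite[Theorem~6]{GSP}. The loss that remains is due to the physical layer, and~\cite{GSP} asks whether it belongs to PLNC itself or to the lattice codes used to implement it.

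The difficulty is already present with two users. Suppose that the receiver wants the sum of two messages from
\[
Y=X_1+X_2+Z .
\]
Lattice codes achieve the rate $\frac12\log_2(P+\frac12)$~\cite{WNPS,NCL,NG}. Revealing one message to the receiver gives the cut-set bound $\frac12\log_2(P+1)$. The gap between these expressions has been open since the lattice schemes were introduced. With $L$ users the achievable rate drops to $\frac12\log_2(P+1/L)$, while the cut-set bound stays the same.

We close this gap for every $L$ and all $P\ge32$ (about $15$~dB). Let $W_1,\dots,W_L$ be independent messages, sent in $N$ channel uses. Let $U$ be their sum, or any other function that determines each message once the others are known. Theorem~\ref{th:oneshot} states that every choice of encoders satisfies
\[
\frac1L\sum_{\ell=1}^L H(W_\ell)\;\le\;\frac N2\log\Big(P+\frac1L\Big)+H(U\mid Y).
\]
This lets us replace the results of~\cite{GSP} by an exact optimum. Over all codes that realize the adder channel, all signatures and all resolution algorithms, the best net rate is $\frac12\log_2(P+1/M)$ (Theorem~\ref{th:main}). It is attained with $S(L)=L$ in place of~\eqref{eq:old}. The strategy that attains it is assembled from known parts; the new result is the upper bound.

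Section~\ref{sec:related} reviews earlier work, Section~\ref{sec:model} defines the class of strategies, and Section~\ref{sec:prelim} collects the results that we quote. The strategy is described in Section~\ref{sec:strategy}. Section~\ref{sec:analysis} analyzes it and proves the upper bound. Section~\ref{sec:discussion} discusses the scope of the results and what remains open.

\section{Related Work}\label{sec:related}

Tree splitting goes back to Capetanakis~\cite{Cap}, and was combined with successive interference cancellation (SIC) by Yu and Giannakis~\cite{YG}. After~\cite{GSP}, exact and asymptotic expressions for random splitting with $K$-packet reception and SIC were derived in~\cite{SDGK}. On a noiseless adder channel, random splitting can be avoided altogether. The superposed receiving protocol of Pfitzmann~\cite{Pf} and Waidner~\cite{Wa}, designed for anonymous communication, splits a collision at the mean of the colliding values and has throughput $1$; see~\cite[Section~5]{FG}. Our resolution algorithm is that protocol applied to user indices.

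The computation rate $\frac12\log_2(P+1/L)$ is due to Wilson \emph{et al.}~\cite{WNPS} and Nam, Chung and Lee~\cite{NCL} for two users, and to Nazer and Gastpar~\cite{NG} in general. Zhu and Gastpar~\cite{ZG} obtained larger rates at low signal-to-noise ratio with non-Gaussian inputs. Ordentlich, Erez and Nazer~\cite{OEN} obtained larger rates with feedback after every channel use. For computing a sum over an erasure multiple-access channel, Khisti, Hern and Narayanan~\cite{KHN} improved on the cut-set bound. We are not aware of such an improvement for the Gaussian channel.

Our proof borrows several techniques. Reverse hypercontractivity was developed as a tool for converses by Liu, van Handel and Verd\'u~\cite{LHV}, and applied to the relay channel by Liu and \"Ozg\"ur~\cite{LO}. An auxiliary noisy observation, tuned to give conditional independence in the Gaussian case, is the device of Ozarow's converse for multiple descriptions~\cite{Oz}. Lemma~\ref{lem:sum} adapts the projection argument of Stam and Blachman~\cite{St,Bl}.

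\section{Model and Problem Statement}\label{sec:model}

The channel and the traffic are those of~\cite{GSP}. Each of $M\ge2$ users is active independently with probability $p\in(0,1)$. The set $\LL$ of active users and its size $L$ are unknown. The active users hold independent uniform messages of $D$ bits. Time is divided into slots of $N$ channel uses. If the users in $\TT$ transmit in a slot, the receiver observes
\begin{equation}
Y=\sum_{m\in\TT}X_m+Z,\qquad \|X_m\|^2\le NP,
\end{equation}
where $Z$ is standard Gaussian in $\RR^N$ and $P>1$. After each slot the receiver may broadcast any amount of error-free feedback.

In~\cite{GSP} the physical layer is required to act as an adder channel, however many users transmit. We formalize this as follows. An \emph{adder code} consists of a finite abelian group $\GG$ of packets with $|\GG|\ge2$, an encoder $\GG\to\RR^N$ for each user, and a decoder $\RR^N\to\GG$. These maps may depend on shared randomness, such as dithers. The decoder is not told $\TT$. The error probability $P_e$ is the largest probability, over all sets $\TT$ and packets $(w_m)_{m\in\TT}$, that the decoder does not output $\sum_{m\in\TT}w_m$. The rate is $N^{-1}\log_2|\GG|$.

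A \emph{PLNC strategy} uses one adder code in all slots, with fresh shared randomness in each, and its receiver sees the channel only through the decoder outputs. The contents of the packets, the feedback, the choice of who transmits and the stopping rule are arbitrary. Both schemes of~\cite{GSP}, with and without SIC, are of this form. We keep $M$, $p$ and $P$ fixed. A sequence of strategies with $N,D\to\infty$ is \emph{reliable} if $P_e\to0$ and the receiver recovers $\LL$ and all messages with probability tending to $1$.

Let $S(L)$ be the expected number of slots given that $L\ge1$ users are active. The throughput and the net rate are
\begin{equation}
\Rres(L)=\frac{L}{S(L)},\qquad \Rnet(L)=\frac{LD}{N\,S(L)} .
\end{equation}
Their averages over $L$, given $L\ge1$, are $\barRres$ and $\barRnet$, and their minima over $L$ are $\Rres^*$ and $\Rnet^*$. The problem is to find the largest limiting net rate of a reliable sequence of PLNC strategies.

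\section{Preliminaries}\label{sec:prelim}

\subsection{Reliable physical-layer network coding}

We apply the main result of Nazer and Gastpar to a network with one receiver for each nonempty set $\TT$. The channel vector and the coefficient vector of that receiver are both the indicator of $\TT$, so its computation rate is $\frac12\log_2(P+1/|\TT|)$. This gives the following statement.

\begin{theorem}[{\cite[Theorems 1 and 2]{NG}}]\label{th:NG}
Let $0<R<\frac12\log_2(P+1/M)$. For all large $n$ there are a prime $q$ of order $n\log n$, an integer $k$ with $(k/n)\log_2q\to R$, encoders $\FF_q^k\to\RR^n$ of power at most $P$ for the $M$ users, and a decoder for each nonempty $\TT$, with the following property. If the users in $\TT$ send independent uniform packets, the decoder for $\TT$ outputs their sum with probability tending to $1$.
\end{theorem}

\subsection{Relative entropy with respect to a Gaussian}

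From now on entropies are in nats. We write $\gamma_t$ for the law $\mathcal N(0,tI_N)$, and $Z_t$ for a vector with this law that is independent of the other variables in the same expression. Also $Z_0=0$. The relative entropy of the law of $V$ with respect to $\gamma_t$ is $\KL(V\|\gamma_t)$. The same quantity for the conditional law of $V$ given $B$, averaged over $B$, is
\begin{equation}\label{eq:KLh}
\KL(V\|\gamma_t\mid B)=\frac N2\ln(2\pi e t)-h(V\mid B)+\frac{\EE\|V\|^2-Nt}{2t}.
\end{equation}
The Donsker--Varadhan formula states that
\begin{equation}\label{eq:DV}
\KL(V\|\gamma_t)=\sup_\phi\Big\{\EE\phi(V)-\ln\int e^\phi\,d\gamma_t\Big\},
\end{equation}
where $\phi$ ranges over bounded measurable functions.

Let $A$ take finitely many values in $\RR^N$, with $\EE\|A\|^2=NQ>0$. For $t>0$ define
\begin{equation}
\Delta_A(t)=\KL(A+Z_t\|\gamma_{Q+t}),\qquad
J_A(t)=\EE\Big\|\EE\Big[\frac{Z_t}{t}-\frac AQ\,\Big|\,A+Z_t\Big]\Big\|^2 .
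\end{equation}
These are related by
\begin{equation}\label{eq:deriv}
\Delta_A'(t)=-\frac{J_A(t)}{2(1+t/Q)^2}.
\end{equation}
To see this, put $\xi=\EE[Z_t/t\mid A+Z_t]$. De Bruijn's identity~\cite{St} reads $\frac{d}{dt}h(A+Z_t)=\frac12\EE\|\xi\|^2$. Since $\EE\langle\xi,A+Z_t\rangle=N$, we obtain from~\eqref{eq:KLh}
\[
-2\Delta_A'(t)=\EE\|\xi\|^2-\frac{N}{Q+t}=\EE\Big\|\xi-\frac{A+Z_t}{Q+t}\Big\|^2 .
\]
Now~\eqref{eq:deriv} follows from $\frac{Z_t}{t}-\frac{A+Z_t}{Q+t}=\frac{Q}{Q+t}\big(\frac{Z_t}{t}-\frac AQ\big)$. In particular, $\Delta_A$ is nonincreasing.

\subsection{Two Gaussian inequalities}

Let $T_tg(x)=\EE g(x+Z_t)$. The first inequality is reverse hypercontractivity, with exponents $0$ and $\theta$ and squared correlation $1-\theta$.

\begin{theorem}[Borell~\cite{Bo}]\label{th:borell}
Let $0\le s<t$ and $\theta=(t-s)/t$. For every bounded measurable $\phi$ on $\RR^N$,
\[
\frac1\theta\ln T_te^{\theta\phi}\le T_s\big(\ln T_{t-s}e^\phi\big)
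\]
at every point of $\RR^N$.
\end{theorem}

\begin{theorem}[Talagrand~\cite{Ta}]\label{th:talagrand}
Every random vector $V$ in $\RR^N$ can be coupled with $V^*\sim\gamma_t$ so that $\EE\|V-V^*\|^2\le2t\,\KL(V\|\gamma_t)$. In particular, $\KL(V\|\gamma_1)\ge\frac12\|\EE V\|^2$.
\end{theorem}

\section{The Proposed Strategy}\label{sec:strategy}

The strategy runs on any adder code with $\GG=\FF_q^k$, where $k\ge3$ and $q>M^2$ is prime.

\subsection{Encoder}

User $\ell$ writes its message as $W_\ell^d\in\FF_q^{k-2}$, so that $D=\lfloor(k-2)\log_2q\rfloor$. Whenever it transmits, it sends the packet $(1,\ell,W^d_\ell)$. The signature thus has two symbols.

\subsection{Decoder}

Suppose that the receiver holds the sum of the packets of a set $\mathcal A$. As $q>M^2$, the first two symbols give the integers $|\mathcal A|$ and $\sum_{\ell\in\mathcal A}\ell$. If $|\mathcal A|=1$, the sum reveals a user and its message. If $|\mathcal A|\ge2$, the receiver computes the mean index of $\mathcal A$.

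\subsection{User resolution}

All active users transmit in the first slot. If there are none, the strategy ends. Otherwise the receiver maintains a partition of $\{1,\dots,M\}$ into intervals, and stores for each interval the sum of the packets of its active users. Initially there is one interval.

Suppose that the set $\mathcal A$ of active users in some interval $[i,j]$ has at least two elements. Let $m$ be the integer part of its mean index. The receiver asks the active users in $[i,m]$ to transmit in the next slot. It obtains the sum for $[m+1,j]$ by subtraction, and replaces $[i,j]$ by these two intervals. It stops when every interval contains exactly one active user. To limit the effect of decoding errors, it also stops after $M$ slots, or on decoding an impossible signature sum.

\section{Analysis}\label{sec:analysis}

\subsection{Length of the contention resolution phase and throughput}

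\begin{theorem}[cf.~\cite{Pf,Wa}]\label{th:slots}
In the absence of decoding errors, the strategy resolves every set of $L\ge1$ users in exactly $L$ slots. On the noiseless adder channel, therefore, $S(L)=L$ and $\barRres=\Rres^*=1$.
\end{theorem}
\begin{IEEEproof}
If $|\mathcal A|\ge2$, then $\min\mathcal A\le m<\max\mathcal A$, so both new intervals contain an active user. After $n$ slots there are thus $n$ intervals, each containing an active user. Each contains exactly one if and only if $n=L$.
\end{IEEEproof}

\subsection{Net rate in bits per channel use}

The decoders of Theorem~\ref{th:NG} know $\TT$ and expect uniform packets. Both requirements can be removed at no cost in rate.

\begin{theorem}\label{th:ach}
For every $P>1$ there is a reliable sequence of PLNC strategies such that $S(L)\to L$ and $\Rnet(L)\to\frac12\log_2(P+1/M)$ for all $1\le L\le M$.
\end{theorem}
\begin{IEEEproof}
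Take the code of Theorem~\ref{th:NG}. Reserve $b=\lceil\sqrt n\rceil$ further channel uses for each user, so that $N=n+Mb$. A transmitting user sends $\sqrt P$ in its own reserved positions and $0$ in the others. This meets the power constraint. Comparing the average output in each reserved block with $\sqrt P/2$ identifies $\TT$ with probability tending to $1$.

Let $\Omega_1,\dots,\Omega_M$ be shared, independent and uniform on $\FF_q^k$. To send $w_m$, user $m$ encodes $w_m+\Omega_m$. The receiver applies the decoder for $\TT$ and subtracts $\sum_{m\in\TT}\Omega_m$; it outputs $0$ if $\TT$ is empty. This is an adder code with $P_e\to0$.

Run the strategy of Section~\ref{sec:strategy} on this code. It uses at most $M$ slots, so a decoding error occurs with probability at most $MP_e$. By Theorem~\ref{th:slots}, the sequence is reliable and $S(L)\to L$. Moreover $D/N\to R$, since $N/n\to1$ and $\log q=o(n)$. Finally, let $R$ increase to $\frac12\log_2(P+1/M)$ along a diagonal sequence.
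\end{IEEEproof}

\subsection{Upper bound}\label{ssec:upper}

We consider one slot with $L\ge2$ transmitters. Let $W=(W_1,\dots,W_L)$ have independent components with finite ranges, and let $X_\ell\in\RR^N$ be a function of $W_\ell$. Put
\[
X=\sum_{\ell=1}^LX_\ell,\qquad X_{-\ell}=X-X_\ell,\qquad Y=X+Z,
\]
and let $W_{-\ell}$ denote all messages except $W_\ell$. Let $U=f(W)$, where $f$ is one-to-one in each argument when the other arguments are fixed. A bar denotes an average over $\ell=1,\dots,L$ in this subsection. In the lemmas we assume that
\begin{equation}\label{eq:norm}
\EE\|X_\ell\|^2=NP,\qquad \EE\langle X_\ell,X_j\rangle=0\quad(j\ne\ell).
\end{equation}
This assumption is removed in the proof of Theorem~\ref{th:oneshot}.

The argument is guided by the identity
\[
\tfrac12\ln(P+1/L)=\tfrac12\ln(1+LP)-\tfrac12\ln L .
\]
For Gaussian inputs, the last term is the information per channel use that the \emph{noiseless} sum $X$ carries about $X_{-\ell}$. We show that a receiver that decodes $U$ must spend this much of its capacity on $W_{-\ell}$. Non-Gaussian inputs produce correction terms of both signs. The work lies in showing that the favorable terms outweigh the others.

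\subsubsection{Changing the noise}

The first lemma compares Gaussian noise with a larger noise that need not be Gaussian and may depend on the signal. It is an entropic form of Theorem~\ref{th:borell}.

\begin{lemma}\label{lem:replace}
Let $A$ and $O$ be random vectors in $\RR^N$, with $A$ a function of a random variable $B$. For $r>0$ and $0\le s<t$,
\[
\KL(A+O\|\gamma_{r+t})\le\KL(A+Z_s\|\gamma_{r+s})+\frac{t}{t-s}\,\KL(O\|\gamma_t\mid B).
\]
\end{lemma}
\begin{IEEEproof}
Put $\theta=(t-s)/t$ and $d=\KL(O\|\gamma_t\mid B)$. Let $\phi$ be bounded and measurable, and let $\psi=\ln T_{t-s}e^\phi$, which is also bounded. Then
\begin{align}
\EE\phi(A+O)&\le\frac1\theta\,\EE\ln\big(T_te^{\theta\phi}\big)(A)+\frac d\theta\label{eq:r1}\\
&\le\EE\psi(A+Z_s)+\frac d\theta\label{eq:r2}\\
&\le\KL(A+Z_s\|\gamma_{r+s})+\ln\int e^\psi d\gamma_{r+s}+\frac d\theta .\label{eq:r3}
\end{align}
Here~\eqref{eq:r1} is~\eqref{eq:DV}, applied given $B$ to the function $o\mapsto\theta\phi(A+o)$. Inequality~\eqref{eq:r2} is Theorem~\ref{th:borell}, and~\eqref{eq:r3} is~\eqref{eq:DV} again. We have $\int e^\psi d\gamma_{r+s}=\int e^\phi d\gamma_{r+t}$. Move the logarithm to the left and take the supremum over $\phi$.
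\end{IEEEproof}

The second lemma bounds the effect of the noise level on a sum of codewords. Its constant does not depend on the number of terms, which is why our threshold on $P$ does not depend on $L$.

\begin{lemma}\label{lem:sum}
Let $A=\sum_{j\in\mathcal J}X_j$, where $\mathcal J\subseteq\{1,\dots,L\}$ is nonempty. For $0<t_0<t_1$,
\[
\Delta_A(t_0)-\Delta_A(t_1)\le\Big(1+\frac{t_0}P\Big)\Big(1+\frac{t_1}P\Big)\frac1{|\mathcal J|}\sum_{j\in\mathcal J}\Delta_{X_j}(t_0).
\]
\end{lemma}
\begin{IEEEproof}
In this proof let $(Z_t)$ be a Brownian motion independent of $W$. Fix $0<s\le t$ and $j\in\mathcal J$, and put $\eta_j=\EE[Z_s/s-X_j/P\mid X_j+Z_s]$. Then
\[
\EE\Big[\frac{Z_t}t-\frac{X_j}P\,\Big|\,A+Z_t\Big]
=\EE\Big[\frac{Z_s}s-\frac{X_j}P\,\Big|\,A+Z_t\Big]
=\EE[\eta_j\mid A+Z_t].
\]
The first equality holds because $\EE[Z_s/s\mid W,Z_t]=Z_t/t$. The second holds because $A+Z_t$ is $X_j+Z_s$ plus a vector independent of $(X_j,Z_s)$. By~\eqref{eq:norm}, $\EE\|A\|^2=N|\mathcal J|P$. Averaging over $j$ and applying Jensen's inequality therefore gives
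\begin{equation}\label{eq:J}
J_A(t)\le\frac1{|\mathcal J|}\sum_{j\in\mathcal J}J_{X_j}(s).
\end{equation}
From~\eqref{eq:deriv}, and from~\eqref{eq:J} with $s=t$,
\begin{equation}\label{eq:J2}
\Delta_A(t_0)-\Delta_A(t_1)\le\frac12\int_{t_0}^{t_1}J_A(t)\,dt\le\frac1{|\mathcal J|}\sum_{j\in\mathcal J}\frac12\int_{t_0}^{t_1}J_{X_j}(t)\,dt .
\end{equation}

The case $\mathcal J=\{j\}$ of~\eqref{eq:J} shows that $J_{X_j}$ is nonincreasing. So is $(1+t/P)^{-2}$, whose mean value on $[t_0,t_1]$ is $(1+t_0/P)^{-1}(1+t_1/P)^{-1}$. By~\eqref{eq:deriv} and Chebyshev's integral inequality,
\[
\Delta_{X_j}(t_0)\ge\frac12\int_{t_0}^{t_1}\frac{J_{X_j}(t)}{(1+t/P)^2}\,dt
\ge\frac{\frac12\int_{t_0}^{t_1}J_{X_j}(t)\,dt}{(1+t_0/P)(1+t_1/P)} .
\]
Substituting this into~\eqref{eq:J2} proves the lemma.
\end{IEEEproof}

\subsubsection{Resampling the messages}

Given $(U,Y)$, draw $W'$ from the conditional law of $W$, independently of $W$. Then $f(W')=U$ almost surely, and $(W,W',Y)$ has the same law as $(W',W,Y)$. Let $X'$ be the sum of the codewords of $W'$, and put
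\[
\varepsilon=\EE\|X-X'\|^2 .
\]
The vector $X'$ will stand in for the noiseless sum. A receiver that knows $U$ need not know $X$, so $\varepsilon$ may be large. The next lemma shows that a large $\varepsilon$ costs rate.

\begin{lemma}\label{lem:copy}
For every $\ell$,
\[
H(W_\ell)+I(W_{-\ell};W')\le\frac N2\ln(1+LP)-\Delta_X(1)+H(U\mid Y)-\frac\varepsilon8 .
\]
\end{lemma}
\begin{IEEEproof}
The pair $(W',W_{-\ell})$ determines $(U,W_{-\ell})$, and hence $W_\ell$. Since the messages are independent, the left-hand side equals $I(W;W')$.

Next, $W$ and $W'$ are independent given $(U,Y)$, and $U$ is a function of each of them. Therefore
\[
I(W;W')+I(W;Y\mid W')=I(W;U,Y,W')=I(W;U,Y)=I(W;Y)+H(U\mid Y).
\]
By~\eqref{eq:KLh}, $I(W;Y)=\frac N2\ln(1+LP)-\Delta_X(1)$. It remains to show that $I(W;Y\mid W')\ge\varepsilon/8$.

The vector $Z'=Y-X'$ has law $\gamma_1$ and is independent of $W'$. Put $\zeta=\EE[Z\mid W,W']$ and $\zeta'=\EE[Z'\mid W,W']$. By Theorem~\ref{th:talagrand},
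\[
I(W;Y\mid W')=I(W,W';Z')=\KL(Z'\|\gamma_1\mid W,W')\ge\tfrac12\EE\|\zeta'\|^2 .
\]
Now $\zeta'-\zeta=X-X'$, and $\EE\|\zeta\|^2=\EE\|\zeta'\|^2$ by symmetry. Hence $\varepsilon\le4\EE\|\zeta'\|^2$.
\end{IEEEproof}

\subsubsection{An auxiliary observation}

We need a lower bound on $I(W_{-\ell};W')$. Fix $a\in(0,1)$ and set
\begin{equation}\label{eq:par}
c=1-a,\qquad\lambda=1-\frac cL,\qquad u=\frac{cP}\lambda,\qquad\tau=\frac{cP}a .
\end{equation}
Let $G\sim\gamma_{acP}$ be independent of $(W,W')$, and define
\begin{equation}
V_\ell=X_{-\ell}+aX_\ell+G,\qquad O_\ell=\frac{V_\ell}\lambda-X' .
\end{equation}
Thus $V_\ell$ is a point on a Brownian bridge from $X_{-\ell}$ to $X$. By~\eqref{eq:norm}, $\EE\|V_\ell\|^2=N(L-1+a)P=N\lambda LP$. We measure how far $V_\ell$ is from Gaussian in three ways: unconditionally, given $W'$, and given $W_{-\ell}$. The three quantities are
\begin{equation}
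\mu_\ell=\KL(V_\ell\|\gamma_{\lambda LP}),\qquad
d_\ell=\KL(O_\ell\|\gamma_u\mid W'),\qquad
\delta_\ell=\KL(aX_\ell+G\|\gamma_{aP}).
\end{equation}
They are finite, because the laws involved are finite Gaussian mixtures. Scaling by $1/a$ shows that $\delta_\ell=\Delta_{X_\ell}(\tau)$.

\begin{lemma}\label{lem:aux}
\[
\frac1L\sum_{\ell=1}^LI(W_{-\ell};W')\ge\frac N2\ln L-\bar\mu+\bar d+\bar\delta-\frac{\varepsilon}{2u}.
\]
\end{lemma}
\begin{IEEEproof}
We have $I(W_{-\ell};V_\ell)\le I(W_{-\ell};W')+I(W_{-\ell};V_\ell\mid W')$ and $h(V_\ell\mid W_{-\ell},W')\ge h(V_\ell\mid W,W')=h(G)$. Hence
\begin{equation}\label{eq:four}
I(W_{-\ell};W')\ge h(V_\ell)-h(V_\ell\mid W_{-\ell})-h(V_\ell\mid W')+h(G).
\end{equation}
By~\eqref{eq:KLh}, three of the terms are
\begin{equation}\label{eq:three}
h(V_\ell)=\frac N2\ln(2\pi e\lambda LP)-\mu_\ell,\qquad
h(V_\ell\mid W_{-\ell})=\frac N2\ln(2\pi eaP)-\delta_\ell,\qquad
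h(G)=\frac N2\ln(2\pi e\,acP).
\end{equation}
For the fourth, write
\[
O_\ell=(X-X')+\frac c\lambda\Big(\frac XL-X_\ell\Big)+\frac G\lambda .
\]
The vectors $X/L-X_\ell$ sum to zero, so their inner products with $X-X'$ cancel in the average over $\ell$. Also $\EE\|X/L-X_\ell\|^2=NP(1-1/L)$ by~\eqref{eq:norm}. Consequently
\[
\frac1L\sum_{\ell}\EE\|O_\ell\|^2=\varepsilon+\frac{NcP}{\lambda^2}\Big(c-\frac cL+a\Big)=\varepsilon+Nu .
\]
Since $h(V_\ell\mid W')=h(O_\ell\mid W')+N\ln\lambda$ and $\lambda^2u=\lambda cP$, identity~\eqref{eq:KLh} gives
\begin{equation}\label{eq:fourth}
\frac1L\sum_\ell h(V_\ell\mid W')=\frac N2\ln(2\pi e\lambda cP)-\bar d+\frac\varepsilon{2u}.
\end{equation}
Average~\eqref{eq:four} over $\ell$ and insert~\eqref{eq:three} and~\eqref{eq:fourth}. The logarithms add up to $\frac N2\ln\frac{\lambda LP\cdot acP}{aP\cdot\lambda cP}=\frac N2\ln L$.
\end{IEEEproof}

The term $\varepsilon/(2u)$ will be absorbed by the term $\varepsilon/8$ of Lemma~\ref{lem:copy}. The other unfavorable term is $\bar\mu$, which we bound in two ways. Neither bound suffices alone, but a convex combination does.

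\begin{lemma}\label{lem:mu}
Suppose that $u>1$, $\tau\ge1$ and $a^2>c$. Then
\begin{align}
\bar\mu-\Delta_X(1)&\le\frac u{u-1}\,\bar d,\label{eq:mu1}\\
\bar\mu-\Delta_X(1)&\le C\,\bar\delta,\label{eq:mu2}
\end{align}
where $C=\frac{a^2}{a^2-c}+\frac3a+\frac1{a^2}$. If $L=2$, then~\eqref{eq:mu2} also holds with $C=\frac{a^2}{a^2-c}+1$.
\end{lemma}
\begin{IEEEproof}
Since $LP/\lambda=LP+u$, scaling by $1/\lambda$ gives $\mu_\ell=\KL(X'+O_\ell\|\gamma_{LP+u})$. Apply Lemma~\ref{lem:replace} with $B=W'$, $A=X'$, $O=O_\ell$ and $(r,s,t)=(LP,1,u)$. As $X'$ has the law of $X$, we get $\mu_\ell\le\Delta_X(1)+\frac u{u-1}d_\ell$. This proves~\eqref{eq:mu1}.

For~\eqref{eq:mu2} we remove user $\ell$, raise the noise level, and then put user $\ell$ back. First apply Lemma~\ref{lem:replace} with $B=W_{-\ell}$, $A=X_{-\ell}$, $O=aX_\ell+G$ and $(r,s,t)=((L-1)P,\tau,aP)$. Here $s<t$ because $a^2>c$. The result is
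\begin{equation}\label{eq:s1}
\mu_\ell\le\Delta_{X_{-\ell}}(\tau)+\frac{a^2}{a^2-c}\,\delta_\ell .
\end{equation}
If $L=2$, then $\Delta_{X_{-\ell}}(\tau)=\delta_{3-\ell}$. Averaging~\eqref{eq:s1} and using $\Delta_X(1)\ge0$ proves the last claim of the lemma.

Second, apply Lemma~\ref{lem:sum} with $t_0=\tau$ and $t_1=\tau+2P$. Since $1+\tau/P=1/a$,
\begin{equation}\label{eq:s2}
\Delta_{X_{-\ell}}(\tau)\le\Delta_{X_{-\ell}}(\tau+2P)+\frac1a\Big(2+\frac1a\Big)\frac1{L-1}\sum_{j\ne\ell}\delta_j .
\end{equation}

Third, Theorem~\ref{th:talagrand} provides a pair $(F,F^*)$ in which $F$ has the law of $X_\ell+Z_\tau$, $F^*$ has law $\gamma_{P+\tau}$, and $\EE\|F-F^*\|^2\le2(P+\tau)\delta_\ell$. Take this pair independent of $X_{-\ell}$, and put
\[
B=(X_{-\ell},F,F^*),\qquad A=X_{-\ell}+F,\qquad O=F^*-F+Z_P .
\]
Then $A$ has the law of $X+Z_\tau$, and $A+O$ has the law of $X_{-\ell}+Z_{\tau+2P}$. Given $B$, the law of $O$ is a translate of $\gamma_P$, so
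\[
\KL(O\|\gamma_P\mid B)=\frac{\EE\|F-F^*\|^2}{2P}\le\frac{\delta_\ell}a .
\]
Lemma~\ref{lem:replace} with $(r,s,t)=(LP+\tau,0,P)$ now gives
\begin{equation}\label{eq:s3}
\Delta_{X_{-\ell}}(\tau+2P)\le\Delta_X(\tau)+\frac{\delta_\ell}a\le\Delta_X(1)+\frac{\delta_\ell}a ,
\end{equation}
where the last step uses $\tau\ge1$. Adding~\eqref{eq:s1}, \eqref{eq:s2} and~\eqref{eq:s3} and averaging over $\ell$ yields~\eqref{eq:mu2}.
\end{IEEEproof}

\subsubsection{The computation capacity}

The lemmas combine into a bound that holds at every block length.

\begin{theorem}\label{th:oneshot}
Let $L\ge2$ and $P\ge32$, or $L=2$ and $P\ge12$. Let $W_1,\dots,W_L$ be independent with finite ranges, and let $X_\ell\in\RR^N$ be a function of $W_\ell$ with $\EE\|X_\ell\|^2\le NP$. Let $Y=\sum_\ell X_\ell+Z$, with $Z\sim\gamma_1$ independent of the messages. If $U=f(W_1,\dots,W_L)$ and $f$ is one-to-one in each argument, then
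\begin{equation}\label{eq:oneshot}
\frac1L\sum_{\ell=1}^LH(W_\ell)\le\frac N2\ln\Big(P+\frac1L\Big)+H(U\mid Y).
\end{equation}
\end{theorem}
\begin{IEEEproof}
Assume first that~\eqref{eq:norm} holds. Lemmas~\ref{lem:copy} and~\ref{lem:aux} give
\begin{equation}\label{eq:comb}
\frac1L\sum_\ell H(W_\ell)\le\frac N2\ln\Big(P+\frac1L\Big)+H(U\mid Y)
+\big(\bar\mu-\Delta_X(1)-\bar d-\bar\delta\big)+\Big(\frac1{2u}-\frac18\Big)\varepsilon .
\end{equation}
Multiply~\eqref{eq:mu1} by $1-1/u$ and~\eqref{eq:mu2} by $1/u$, and add. This gives
\[
\bar\mu-\Delta_X(1)\le\bar d+\frac Cu\,\bar\delta .
\]
The last two terms of~\eqref{eq:comb} are therefore nonpositive, provided that Lemma~\ref{lem:mu} applies and $u\ge\max\{C,4\}$.

If $P\ge32$, take $a=3/4$. Then $a^2>c$, $\tau=P/3\ge1$, and
\[
u\ge\frac P4\ge8,\qquad C=\frac95+4+\frac{16}9=\frac{341}{45}<8 .
\]
If $L=2$ and $P\ge12$, take $a=7/10$. Then $a^2>c$, $\tau=3P/7\ge1$, and
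\[
u=\frac{6P}{17}>4,\qquad C=\frac{49}{19}+1<4 .
\]
This proves~\eqref{eq:oneshot} under~\eqref{eq:norm}.

In the general case, subtract from each $X_\ell$ its mean. This does not increase the power, and it shifts $Y$ by a constant. Concatenate $n$ independent copies of the system, applying $f$ to each copy. Append $L$ further channel uses. In the $\ell$-th of these, user $\ell$ sends the constant that brings its expected energy to exactly $(nN+L)P$, and the other users send $0$. The new system satisfies~\eqref{eq:norm} in dimension $nN+L$, and the appended outputs are independent of all else. Hence
\[
\frac nL\sum_\ell H(W_\ell)\le\frac{nN+L}2\ln\Big(P+\frac1L\Big)+nH(U\mid Y).
\]
Divide by $n$ and let $n\to\infty$.
\end{IEEEproof}

The \emph{computation capacity} is the supremum of the rates $N^{-1}\log_2|\GG|$ at which the sum of $L$ independent uniform elements of a finite abelian group $\GG$ can be decoded with vanishing error probability as $N\to\infty$. The group may vary with $N$.

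\begin{corollary}\label{cor:cap}
Let $L$ and $P$ be as in Theorem~\ref{th:oneshot}. Every code that delivers the sum of $L$ independent uniform elements of $\GG$ with average error probability at most $P_e$ satisfies
\begin{equation}\label{eq:fano}
(1-P_e)\log_2|\GG|\le\frac N2\log_2\Big(P+\frac1L\Big)+1 .
\end{equation}
The computation capacity equals $\frac12\log_2(P+1/L)$.
\end{corollary}
\begin{IEEEproof}
Fix a value of the shared randomness for which the average error probability is at most $P_e$. Apply Theorem~\ref{th:oneshot} to $U=\sum_\ell W_\ell$, and use Fano's inequality $H(U\mid Y)\le\ln2+P_e\ln|\GG|$. Achievability is Theorem~\ref{th:NG} with $M=L$.
\end{IEEEproof}

\subsection{Optimal net rate}

We can now solve the problem posed in Section~\ref{sec:model}.

\begin{theorem}\label{th:main}
Let $M\ge2$ and $P\ge32$. Every reliable sequence of PLNC strategies satisfies
\[
\limsup\Rnet(L)\le\frac12\log_2\Big(P+\frac1M\Big)\qquad\text{for all }1\le L\le M .
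\]
The strategy of Section~\ref{sec:strategy} attains this bound for all $L$ simultaneously, with $S(L)\to L$. In particular, the optimal limiting values of $\barRnet$ and $\Rnet^*$ both equal $\frac12\log_2(P+1/M)$.
\end{theorem}
\begin{IEEEproof}
Fix $L$ and let $t=(LD-\sqrt D)/\log_2|\GG|$. Condition on an active set of size $L$, and on all the randomness that is shared or held by the receiver. The tuple of messages is still uniform over $2^{LD}$ values. The output of the receiver is a function of the string of decoded sums, and there are at most $2|\GG|^t$ strings of length at most $t$. The probability of stopping within $t$ slots with the correct output is therefore at most
\[
2|\GG|^t2^{-LD}=2^{1-\sqrt D}.
\]
The event $|\LL|=L$ has a fixed positive probability, so the failure probability given this event tends to $0$. It follows that $S(L)\ge(1-o(1))t$, and hence
\[
\Rnet(L)\le(1+o(1))\frac{\log_2|\GG|}N .
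\]
The adder code must work when all $M$ users transmit. The upper bound thus follows from~\eqref{eq:fano} with $M$ transmitters. The second claim is Theorem~\ref{th:ach}. The third follows because $L$ takes finitely many values.
\end{IEEEproof}

\subsection{Evaluation}

With $K=1$, the worst-case throughput guaranteed in~\cite{GSP} is $1/3$ without SIC and $2/3$ with SIC. For any $K$, both schemes have $S(L)>L$ when $L>K$, since a random split may leave one group empty. Splitting at the mean removes this loss.

Table~\ref{table} compares the net rates. It includes the values $P=100$ and $M=1031$ used in~\cite{GSP}. The optimum exceeds $\frac12\log_2P$ for every $M$, but only slightly when $M$ is large. The cut-set bound left room for a gain of $\frac12\log_2(1+1/P)$, independent of $M$, from a better physical layer. Theorem~\ref{th:main} rules out such a gain. For $P\ge32$ this answers the question raised in~\cite{GSP}: the loss is inherent to computing the sum, and no part of it is caused by the lattice construction of~\cite{NG}.

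\begin{table}[h]
\centering
\caption{Limiting net rates in bits per channel use.}\label{table}
\begin{tabular}{rcccc}
$P$ & Scheme of~\cite{GSP} & Optimum, $M=1031$ & Optimum, $M=2$ & Cut-set bound\\ \hline
$32$ & $2.50000$ & $2.50002$ & $2.51118$ & $2.52220$\\
$100$ & $3.32193$ & $3.32194$ & $3.32553$ & $3.32911$
\end{tabular}
\end{table}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{th:oneshot} requires only that the decoded function is one-to-one in each argument. It therefore covers every linear combination with nonzero coefficients over a finite field, and nonlinear network codes as well. Changing the function that the receiver computes does not increase the rate.

The restriction to PLNC strategies in Theorem~\ref{th:main} is essential. A receiver that stores channel outputs and decodes the users jointly can reach the sum capacity $\frac12\log_2(1+LP)$ without knowing $L$ in advance~\cite{YKE}. One can also design the physical layer for collisions of at most $K\ge2$ users only. Its rate is then limited to $\frac12\log_2(P+1/K)$ by Corollary~\ref{cor:cap}.

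It also matters that feedback arrives only between slots. With feedback after every channel use, two users can compute at a rate above $\frac12\log_2(P+\frac34)$~\cite{OEN}. Together with Corollary~\ref{cor:cap}, this shows that such feedback strictly increases the two-user computation capacity for $P\ge12$.

Our results do not determine the optimum at low signal-to-noise ratio, and some threshold on $P$ is necessary. For $P<e$, the users can transmit at power $e$ during a fraction $P/e$ of the slot. This achieves at least $P/(2e)$ nats per channel use, which exceeds $\frac12\ln(P+1/L)$ when $L$ is large. The smallest threshold for which Theorem~\ref{th:oneshot} holds for all $L$ thus lies between $e$ and $32$. Its value remains open, as does the case of unequal received powers.

\end{document}
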